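# The zero–one law and the law of large numbers for random walks in mixing random environments

Claude

*Autonomous unpublished manuscript*

**Abstract.** We prove the directional zero–one law, and the law of large numbers with a deterministic velocity, for random walks in uniformly elliptic, ratio weak mixing environments on $\mathbb Z^d$, for every $d\ge2$. This class contains all strong-mixing Gibbsian environments. No ballisticity condition is assumed, and the exponential mixing rate may be arbitrarily small.

## 1. Introduction

An environment $\omega$ assigns to each $x\in\mathbb Z^d$ a probability vector $\omega(x,\cdot)$ on the $2d$ unit steps. Throughout, its law $P$ is stationary and uniformly elliptic: $\omega(x,e)\ge\kappa>0$. Let $P_x^\omega$ be the law of the walk $X$ started at $x$ in $\omega$. Put $\mathbb P_x=P\otimes P^\omega_x$ and $\mathbb P=\mathbb P_0$. For a unit vector $\ell$ let
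$$A_\ell=\{X_t\cdot\ell\to+\infty\}.$$

Our mixing assumption is Alexander's *ratio weak mixing* [Al]. Write
$$\psi(A,B)=C_0\sum_{x\in A,\,y\in B}e^{-\gamma|x-y|}.$$

**(RM)** There are $C_0,\gamma>0$ such that, for all finite $A,B\subset\mathbb Z^d$ with $\psi(A,B)\le1$ and all events $F\in\sigma(\omega_A)$, $F'\in\sigma(\omega_B)$,
$$|P(F\cap F')-P(F)P(F')|\le\tfrac12\psi(A,B)\,P(F)P(F').$$

**Theorem 1.** *Let $d\ge2$ and assume* (RM).

*(a) For every unit vector $\ell$, $\mathbb P(A_\ell)\in\{0,1\}$.*

*(b) There is a deterministic $v\in\mathbb R^d$ such that $X_t/t\to v$, $\mathbb P$-almost surely.*

The theorem covers the following environments.

- Those satisfying Guo's condition $(*)$ in [G], in particular the Dobrushin–Shlosman strong-mixing Gibbsian environments. To get (RM), apply $(*)$ with $\Delta=B$ and $V=\Lambda\setminus A$, then with $V=\Lambda$, and let the box $\Lambda$ increase to $\mathbb Z^d$.
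- All finite-range dependent environments (take $C_0$ large).
- Local functions of the ferromagnetic Ising model in any dimension, at any temperature above the critical one or in any nonzero field; see [Al, Ot].

### Previous results

For i.i.d. environments, Kalikow [K] proved that $\mathbb P(A_\ell\cup A_{-\ell})\in\{0,1\}$. Sznitman–Zerner [SZ] and Zerner [Z2] showed that the velocity exists and takes at most two values. Zerner and Merkl [ZM] proved (a) for $d=2$. Berger [Be] showed that at most one value of the velocity is nonzero when $d\ge5$.

In 2026, OpenAI proved (a) for $d\ge3$, first for i.i.d. environments [O1] and then for finite-range dependent ones [O2]. They also proved that directional transience implies ballisticity in the i.i.d. case [O3].

For infinite-range dependence, (b) was known under ballisticity conditions [R1, CZ]. Without them, Rassoul-Agha [R2] and Guo [G] proved that the velocity takes at most two values. Guo also proved that at most one of these is nonzero when $d\ge5$. To my knowledge, both parts of Theorem 1 were open for strong-mixing Gibbsian environments in every dimension $d\ge2$.

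Some quantitative mixing is necessary: both parts fail for certain polynomially mixing environments in $d\ge3$ [BZZ]. We do not address whether transience implies $v\neq0$ under (RM).

### Method

Under finite-range dependence, paths a fixed distance apart are independent. Under (RM) their interaction $\psi$ accumulates along the paths. This creates two obstacles.

First, a transient walk might visit exponentially many sites below height $n$. It would then never decouple from its past, and no regeneration argument could start. We exclude this by a self-improving inequality for an annealed cost function $\beta$ (Sections 3 and 4).

Second, two walks might interact strongly without ever coming close. We show that if both $A_\ell$ and $A_{-\ell}$ have positive probability, then $\beta$ vanishes identically (Proposition 10). The walk can then hit any point at distance $r$ at cost $e^{-o(r)}$, which beats every exponential mixing rate (Lemma 11).

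I take three ideas from [O1, O2]:

- starting a descending walk at the endpoint of an ascending one, and paying for this alignment with the running maxima of the endpoint posteriors;
- telescoping entropy over scales;
- making trials at tilted records.

They are combined here at a single scale, without i.i.d. regeneration blocks. That opposite walks rarely meet in a common environment is the idea of [ZM]. Forced steps come from [CZ], and regeneration with thin paths from [G]. No result of these papers is used as an input.

## 2. Preliminaries

Constants $c,C>0$ depend only on $P$ and $\ell$. Constants in $O(\cdot)$ may also depend on quantities fixed within a proof. $B(x,r)$ is a closed Euclidean ball. "Given the past" refers to conditioning $\mathbb P$ on the past trajectory only.

Paths are nearest-neighbour and start at $0$ unless stated otherwise. In sums, and in $\psi$, a path stands for its set of sites. The endpoint of $\pi$ is $\pi_*$. In a concatenation $\pi\pi'$, the second path is translated to start at $\pi_*$. We write $e^k$ for $k$ steps $e$, and $\theta_tX=(X_{t+s}-X_t)_{s\ge0}$.

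Let $\omega(\pi)$ be the product of the transition probabilities along $\pi$, and let $w(\pi)=E\,\omega(\pi)$. A *family* is a set $\mathcal F$ of finite paths, none a proper initial segment of another. Its weight $w(\mathcal F)=\sum_{\pi\in\mathcal F}w(\pi)$ is the probability that $X$ begins with a member of $\mathcal F$.

If $\psi(A,B)\le1$ and $f,g\ge0$ depend on $\omega_A,\omega_B$ respectively, then (RM) gives
$$\tfrac12\,Ef\,Eg\le E[fg]\le2\,Ef\,Eg.\tag{1}$$

This remains true for $g=P_z^\omega(\mathcal B)$, where $\mathcal B$ is any measurable set of infinite paths contained in $\mathcal C=\{Y:\psi(A,Y)\le1\}$. Indeed, $\mathcal C$ is the decreasing limit of the events $\{\psi(A,Y[0,t])\le1\}$. So (1) holds for intersections of cylinder events with $\mathcal C$, and the monotone class theorem applies. We extend other path inequalities to infinite paths in the same way.

We check the condition $\psi\le1$ using
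$$\psi(A,B)\le C\sum_{x\in B}e^{-\gamma\,\mathrm{dist}(x,A)/2}.\tag{2}$$

Suppose that, in $\pi\alpha\pi'$, the departure sites of $\pi$ and the sites of the translated $\pi'$ have $\psi\le1$. Since $\kappa^{|\alpha|}\le\omega(\alpha)\le1$, (1) gives
$$\tfrac12\kappa^{|\alpha|}w(\pi)w(\pi')\le w(\pi\alpha\pi')\le2w(\pi)w(\pi').\tag{3}$$

For a unit vector $u$, fix a step $e_u$ with $e_u\cdot u\ge d^{-1/2}$, and put
$$\Phi_u(\pi)=\sum_{x\in\pi}e^{-\gamma x\cdot u/2}.$$
A path *ends at a $u$-record* if $x\cdot u\le\pi_*\cdot u$ for all $x\in\pi$. It is a *$u$-bridge* if also $x\cdot u\ge0$ for all $x\in\pi$. The next lemma follows at once from (2) and (3).

**Lemma 2.** *For $M\ge2$ let $L=L(M)=\lceil C_1\log M\rceil$, with $C_1$ large. If $\pi$ ends at a $u$-record and $\Phi_u(\pi')\le M$, then (3) holds with $\alpha=e_u^L$. Likewise, for measurable $\mathcal B\subset\{\Phi_u\le M\}$,*
$$\tfrac12\kappa^Lw(\pi)\mathbb P(\mathcal B)\le\mathbb P(\pi e_u^L\mathcal B)\le2w(\pi)\mathbb P(\mathcal B).$$

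**Lemma 3.** *Let $\mathcal B$ be a $\theta_1$-invariant event with $\mathbb P(\mathcal B,\Phi_u(X)<\infty)>0$. Then $\mathcal B$ holds a.s. on $\{\sup_tX_t\cdot u=\infty\}$.*

*Proof.* By Lemma 2, $\mathbb P(\mathcal B\mid X[0,t])$ is bounded away from zero at $u$-records. By Lévy's theorem it converges to $1_{\mathcal B}$. ∎

Let $D_u=\{X_t\cdot u\ge0\text{ for all }t\}$. We use three standard consequences of ellipticity.

**(E1)** $A_u=\{\inf_tX_t\cdot u>-\infty\}$ a.s. Indeed, each visit to a fixed slab gives a fixed chance of going below any given level.

**(E2)** If $\mathbb P(A_u)>0$, then $P_0^\omega(D_u)>0$ for a.e. $\omega$. Decomposing by the time and place of the minimum gives $\mathbb P(D_u)>0$. By mixing, a.s. some site $ke_u$ with $k\ge0$ has positive quenched probability of never going below its own level. That site can be reached by $k$ steps $e_u$.

**(E3)** There is a constant $a_0$ such that $\mathbb P(0\le X_t\cdot u\le m\text{ for all }t\le e^{a_0m})\le e^{-m}$ for $m\ge1$. Indeed, $\lceil\sqrt d\,(m+1)\rceil$ consecutive steps $e_u$ leave the slab.

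## 3. The cost of following a line

Let $\mathcal T(x,\rho)$ be the family of paths that stay within distance $\rho$ of the segment $[0,x]$ and are stopped on first entering $B(x,\rho)$. For $x\in\mathbb R^d$ define, with $n$ real,
$$\beta(x)=\sup_{\varepsilon>0}\ \limsup_{n\to\infty}\ -\frac1n\log w(\mathcal T(nx,\varepsilon n)).$$
This is an annealed, confined version of the Lyapunov exponents of [Z1].

The function $\beta$ is positively homogeneous, and $0\le\beta(x)\le C|x|$. It is lower semicontinuous, because $w(\mathcal T(x,\rho))\le w(\mathcal T(x',\rho+|x-x'|))$.

Call $\lambda\in\mathbb R^d$ *admissible* if $\lambda\cdot x\le\beta(x)$ for all $x$. Admissible vectors satisfy $|\lambda|\le C$.

**Lemma 4.** *(a) $\beta$ is subadditive. Hence, if $\beta\not\equiv0$, there is a nonzero admissible $\lambda$.*

*(b) If $\lambda$ is admissible and $\mathcal F$ is a family of $u$-bridges with $\Phi_u\le M$, where $M\ge2$, then*
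$$\sum_{\pi\in\mathcal F}w(\pi)e^{\lambda\cdot\pi_*}\le M^C.$$

*(c) For admissible $\lambda$, put $\Delta_N=\max_{0\le s\le t\le N}\lambda\cdot(X_t-X_s)$. Then $\mathbb Ee^{\Delta_N}\le N^C$ for $N\ge2$, and $\Delta_N=O(\log N)$ a.s.*

*Proof.* We first convert tubes into bridges. If $x\cdot u>0$ and $\varepsilon>0$, then for all large $n$ there is a family $\mathcal F$ of $u$-bridges in a ball of radius $O(n)$, with a common endpoint $z$, such that
$$|z-nx|\le\varepsilon n,\qquad w(\mathcal F)\ge e^{-n(\beta(x)+\varepsilon)}.\tag{4}$$
To see this, take $\mathcal T(nx,\varepsilon'n)$ with $\varepsilon'$ small. Add $\lceil2\sqrt d\,\varepsilon'n\rceil$ steps $e_u$ at both ends, and keep the best of the $O(n^d)$ endpoints.

Conversely, let $\mathcal F$ be a finite family of $u$-bridges with $\Phi_u\le M$ and common endpoint $z$, and let $L=L(M)$. By Lemma 2, the $k$-fold concatenation $(\mathcal Fe_u^L)^k$ has weight at least $(M^{-C}w(\mathcal F))^k$. Its paths stay within bounded distance of $[0,k(z+Le_u)]$. Hence
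$$\beta(z+Le_u)\le-\log w(\mathcal F)+C\log M.\tag{5}$$
This extends to infinite families by exhaustion.

(a) If $x,y$ point in opposite directions, or one is zero, subadditivity follows from homogeneity and $\beta\ge0$. Otherwise choose $u$ with $x\cdot u>0$ and $y\cdot u>0$. Join the two families from (4) by $O(\log n)$ steps $e_u$, using Lemma 2. Then apply (5) with $M=O(n^d)$. For large $n$ this gives $z'$ with
$$|z'-x-y|\le3\varepsilon,\qquad\beta(z')\le\beta(x)+\beta(y)+3\varepsilon.$$
Lower semicontinuity gives subadditivity. The second assertion is the Hahn–Banach theorem.

(b) For a common endpoint this follows from (5). In general we may assume that $\mathcal F$ is finite; call its sum $S$. The family $(\mathcal Fe_u^L)^k$ has sum at least $(M^{-C}S)^k$. It consists of bridges of length $O(k)$, with $O(k^d)$ possible endpoints. So its sum is $O(k^C)$ by the first case. Let $k\to\infty$.

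(c) Assume $\lambda\ne0$. For $k>0$, let $\mathcal F$ be the family of $\lambda/|\lambda|$-bridges of length at most $N$ that are stopped when $\lambda\cdot x$ first reaches $k$. By (b), $w(\mathcal F)\le N^Ce^{-k}$.

If $\Delta_N\ge k$, then $\theta_sX$ begins with a member of $\mathcal F$ for some $s\le N$. Sum over $s$ and the value of $X_s$, using the quenched Markov property and stationarity. This gives $\mathbb P(\Delta_N\ge k)\le N^Ce^{-k}$. Both claims follow, since $\Delta_N\le CN$. ∎

Put $b(u)=\inf\{\beta(x):x\cdot u=1\}$. The vector $b(u)u$ is admissible. Call $u$ *cheap* if $b(u)=0$.

**Lemma 5.** *If $\mathbb P(A_u)>0$, then $u$ is cheap.*

*Proof.* The idea is to follow a nearly optimal path by a typical one. The latter gains height at no cost, and the former shields it from the past.

Let $\mathcal W$ be the family of $u$-bridges of length at most $e^{a_0m}$ that are stopped when $x\cdot u$ first reaches $m$. By (E2) and (E3), $w(\mathcal W)\ge\mathbb P(D_u)/2>0$ for large $m$.

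Write $b=b(u)$, $K=4a_0/\gamma$ and $n=Km$. Fix $\varepsilon<1/2$, and fix $x$ with $x\cdot u=1$ and $\beta(x)\le b+\varepsilon$. Take $\mathcal F$ from (4), and consider the family of bridges
$$\mathcal F\,e_u^{\lceil\log^2n\rceil}\,\mathcal W.$$

The first piece has $O(n^d)$ sites, at distance at least $d^{-1/2}\log^2n$ from the last piece. So (2) and (3) show that the family has weight at least $e^{-n(b+2\varepsilon)-o(n)}$. Its members satisfy
$$\Phi_u\le O(n^d)+(e^{a_0m}+1)e^{-\gamma n/4}=O(n^d).$$
Lemma 4(b), with $\lambda=bu$, now gives
$$-n(b+2\varepsilon)+b\big((1-\varepsilon)n+m\big)\le o(n).$$
Thus $b\le K\varepsilon(2+b)$. Since $K$ does not depend on $\varepsilon$, we get $b=0$. ∎

## 4. Reduction to coexistence

**Lemma 6.** *Let $u$ be cheap. Uniformly in $a\ge0$, the expected number of sites of the slab $\{a-n\le x\cdot u\le a\}$ visited before the walk enters $\{x\cdot u>a\}$ is at most $e^{o(n)}$.*

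*Proof.* Kill the walk when it enters $\{x\cdot u>a\}$. Fix $\varepsilon>0$, and fix $x$ with $x\cdot u=2$ and $\beta(x)\le\varepsilon$. Choose $s>0$ so that the open convex cone $\mathcal K=\{y:y\cdot u>s|y|\}$ contains $x$ and $e_u$. Call a visited site $y$ of the slab *exposed* if no site of $y+\mathcal K$ was visited before the first visit to $y$.

At that first visit, consider making $\lceil\varepsilon n\rceil$ steps $e_u$ and then following a path of $\mathcal T(nx,\delta n)$. For small $\delta$ this kills the walk, and the tube is at distance at least $\delta n$ from the complement of $y+\mathcal K$. By (2) and (3), for large $n$ it has probability at least $e^{-C\varepsilon n}$ given the past. It takes place within a distance $R=O(n)$ of $y$.

Start a trial at each first visit to an exposed site $y$, unless a trial is already running, and end it on leaving $B(y,R)$. The expected number of trials is at most $e^{C\varepsilon n}$. So the expected number of exposed sites is $O(n^de^{C\varepsilon n})$.

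Finally, let $y$ be any visited site of the slab. The first visited site of $\{y\}\cup(y+\mathcal K)$ is exposed and lies within distance $n/s$ of $y$. The expectation in the lemma is therefore $O(n^{2d}e^{C\varepsilon n})$, with $C$ independent of $\varepsilon$. ∎

**Lemma 7.** *If $\mathbb P(A_u)>0$, the exit time from $\{|x\cdot u|\le n\}$ is a.s. at most $e^{o(n)}$.*

*Proof.* By Lemmas 5 and 6 and Borel–Cantelli, a.s. the walk stays within distance $e^{o(n)}$ of $0$ until this exit time.

Fix $\varepsilon\in(0,1)$. By this bound and (E2), for large $m$ there is a finite family $\mathcal W$ of $u$-bridges in $B(0,e^{\varepsilon m})$, stopped when $x\cdot u$ first reaches $m$, with the following property. Its quenched weight is at least $e^{-\varepsilon m}$ with $P$-probability at least $1-\varepsilon/4$. Call $x$ *good* if the translate of $\mathcal W$ to $x$ has at least this quenched weight.

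Put $x_0=0$ and
$$x_{k+1}=x_k+z_k+\lceil C\varepsilon m\rceil e_u.$$
If $x_k$ is good, $z_k$ is the displacement in $\mathcal W$ carrying the most quenched weight; that weight is at least $e^{-(d+2)\varepsilon m}$. Otherwise $z_k=\lceil\sqrt d\,m\rceil e_u$.

If $C$ is large, (2) shows that the sites inspected at stage $k$ have $\psi\le1$ with those inspected earlier. By (1), given the earlier outcomes, $x_k$ is bad with probability at most $\varepsilon/2$. Hence, except with probability $e^{-c'n}$, at most a fraction $\varepsilon$ of the first $\lceil3n/m\rceil$ stages are bad. Here $c'>0$ depends on $\varepsilon$ and $m$.

In that case, with quenched probability at least $e^{-C\varepsilon n}$, the walk increases $x\cdot u$ by more than $2n$ within $O(n)$ steps. By stationarity and Borel–Cantelli, a.s. for all large $n$ this holds from every site of $B(0,e^{c'n/(2d)})$. The quenched probability of staying in both this ball and the slab for time $e^{(C+1)\varepsilon n}$ is then summable in $n$. Together with the first paragraph, this proves the lemma. ∎

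**Proposition 8.** *If $0<\mathbb P(A_\ell)<1$, then $\mathbb P(A_{-\ell})>0$.*

*Proof.* Suppose $-\ell$ is not cheap. Lemma 4(c), with $\lambda=-b(-\ell)\ell$, shows that up to time $t$ the process $X\cdot\ell$ never decreases by more than $O(\log t)$. By Lemma 7, $\max_{s\le t}|X_s\cdot\ell|/\log t\to\infty$. Together these give $\mathbb P(A_\ell)=1$, contrary to assumption.

So $-\ell$ is cheap. Lemma 6, with $u=-\ell$ and $a=0$, gives $\Phi_\ell(X)<\infty$ a.s. on $D_\ell$. By Lemma 3, $A_\ell$ holds a.s. on $\{\sup_tX_t\cdot\ell=\infty\}$. The complementary event therefore has positive probability, and it is $A_{-\ell}$ by (E1). ∎

## 5. Consequences of coexistence

In Sections 5 and 6 we assume, for a contradiction, that
$$\mathbb P(A_\ell)>0\quad\text{and}\quad\mathbb P(A_{-\ell})>0.\tag{6}$$
Call $h(x)=x\cdot\ell$ the *height*. Put $e=e_\ell$ and $T_m=\inf\{t:h(X_t)\ge m\}$. "Record" means $\ell$-record.

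### 5.1 Regeneration

Let $f(s)=K_0(e^{\gamma s/8}-1)$. Call a path *thin* if its heights are nonnegative and, for every $s\ge0$, it has at most $f(s)$ nonzero sites of height at most $s$. Let $G$ be the set of infinite thin paths.

We fix $K_0$ so large that $f(d^{-1/2})\ge2$ and $\mathbb P(G)>0$. The latter is possible by Lemmas 5 and 6 with $u=-\ell$: take one step $e$, followed by a path in $D_\ell$. By (E1), $G\subset A_\ell$ a.s.

For some $M_0\ge2$, all thin paths satisfy
$$\Phi_\ell(\pi)\le\sum_{x\in\pi}e^{-\gamma h(x)/6}\le M_0.\tag{7}$$
In Sections 5 and 6, $L=L(M_0)$. Since $f$ is superadditive,
$$\text{if $\pi,\pi'$ are thin and $\pi$ ends at a record, then $\pi\pi'$ is thin.}\tag{8}$$

Call $t\ge L$ a *cut* if $X[0,t-L]$ ends at a record, the next $L$ steps are $e$, and $\theta_tX\in G$. Let $\hat{\mathbb P}=\mathbb P(\cdot\mid G)$. Put $\tau_0=0$, and let $\tau_{k+1}$ be the first cut at or after time $\tau_k+L$. Then $\tau_{k+1}-\tau_k=\tau_1\circ\theta_{\tau_k}$.

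**Lemma 9.** *Under $\hat{\mathbb P}$ all $\tau_k$ are finite, and with $C_2=4\kappa^{-L}$,*
$$C_2^{-1}\hat{\mathbb P}\le\hat{\mathbb P}(\theta_{\tau_k}X\in\cdot\mid X[0,\tau_k])\le C_2\hat{\mathbb P}.\tag{9}$$
*Moreover $\hat{\mathbb E}\log\tau_1<\infty$, and $h(X_t)/\max_{s\le t}h(X_s)\to1$, $\hat{\mathbb P}$-a.s.*

*Proof.* By Lemma 2, at each record the conditional $\mathbb P$-probability of a later cut is at least $c$. So $\tau_1<\infty$ a.s. on $G$, by Lévy's theorem.

Let $\pi$ be a possible value of $X[0,\tau_k]$ on $G$. For $X\in\pi G$ and $s\le|\pi|$, (8) shows that $\theta_sX\in G$ exactly when the part of $\pi$ after time $s$ is thin. So $\pi$ determines the earlier cuts, and
$$G\cap\{X[0,\tau_k]=\pi\}=\pi G.$$
Lemma 2 now gives (9), and finiteness of all $\tau_k$ follows by induction.

Let $H_k=h(X_{\tau_k}-X_{\tau_{k-1}})$. By Lemma 2 and (8), for each integer $n\ge1$ the time $T_n+L$ is a cut with $\hat{\mathbb P}$-probability at least $c$. In that case some $h(X_{\tau_k})$ lies in $[n,n+L+1]$.

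Suppose $\hat{\mathbb E}H_1=\infty$. Then (9) and the martingale law of large numbers for truncations of the $H_k$ give $(H_1+\dots+H_k)/k\to\infty$. The integers $n$ just described would have density zero a.s., contradicting bounded convergence. So $\hat{\mathbb E}H_1<\infty$.

By (E3), $\hat{\mathbb P}(\tau_1>e^{a_0m})\le\hat{\mathbb P}(H_1>m)+Ce^{-m}$, so $\hat{\mathbb E}\log\tau_1<\infty$.

By (9) and Borel–Cantelli, $H_k=o(k)$, while $h(X_{\tau_k})\ge k/\sqrt d$. For $\tau_k\le t\le\tau_{k+1}$, both $h(X_t)$ and its running maximum lie between $h(X_{\tau_k})$ and $h(X_{\tau_{k+1}})$. This gives the last claim. ∎

### 5.2 The cost vanishes in every direction

**Proposition 10.** *Under (6), $\beta\equiv0$.*

*Proof.* Otherwise take an admissible $\lambda\ne0$, and put $u=-\lambda/|\lambda|$. We show that both kinds of trajectories drift in direction $u$, and then apply Lemma 3.

Let $\xi_k=\lambda\cdot X_{\tau_k}$. For $R>0$ put
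$$\sigma_0=0,\qquad\sigma_{j+1}=\inf\{k>\sigma_j:|\xi_k-\xi_{\sigma_j}|\ge R\},\qquad\sigma=\sigma_1.$$

There is a thin bridge $\alpha$ with $\lambda\cdot\alpha_*\ne0$. Take $\alpha=e$ if $\lambda\cdot e\neq0$. Otherwise take $\alpha=ee'$, where $e'$ is a step with $\lambda\cdot e'\ne0$ and $h(e')\ge0$. The events $\alpha^je^LG$, with $j$ large, show that $\hat{\mathbb P}(\max_{k\le k_0}|\xi_k|\ge2R)>0$ for some $k_0$. By (9), $\sigma$ has an exponential tail. Using (9) again,
$$\hat{\mathbb E}\log\tau_\sigma\le\hat{\mathbb E}\sum_{k=1}^{\sigma}\log(1+\tau_k-\tau_{k-1})\le C_2\,\hat{\mathbb E}\sigma\;\hat{\mathbb E}\log(1+\tau_1)<\infty.$$
So (9) and Borel–Cantelli give $\log\tau_{\sigma_j}=o(j)$ a.s.

By (9) and Lemma 4(c), for all $N\ge2$ and $j\ge1$,
$$\big(C_2^{-1}\hat{\mathbb E}[e^{\xi_\sigma};\tau_\sigma\le N]\big)^j\le\hat{\mathbb E}e^{\Delta_{Nj}}\le C(Nj)^C.$$
Letting $j\to\infty$ and then $N\to\infty$ gives $\hat{\mathbb E}e^{\xi_\sigma}\le C_2$, for every $R$. Since $|\xi_\sigma|\ge R$,
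$$\hat{\mathbb E}e^{\xi_\sigma/2}\le(1+C_2)e^{-R/2}.$$
Fix $R$ so that this is at most $1/(2C_2)$. Then (9) gives $\hat{\mathbb E}\exp(\xi_{\sigma_j}/2)\le2^{-j}$. Hence a.s. $\xi_{\sigma_j}\le-j$ for all large $j$.

For $\tau_{\sigma_j}\le t\le\tau_{\sigma_{j+1}}$ we have $\log t=o(j)$, and Lemma 4(c) gives $\lambda\cdot X_t\le-j+O(\log t)$. Thus $X_t\cdot u/\log t\to\infty$ a.s. on $G$. In particular, $\Phi_u(X)<\infty$ and $\sup_tX_t\cdot u=\infty$ a.s. on $G$.

The same argument for $-\ell$, with the same $\lambda$, gives $\mathbb P(A_{-\ell},\Phi_u(X)<\infty)>0$. By Lemma 3, $A_{-\ell}$ then holds a.s. on $G$, which is impossible. ∎

Let $\psi_r(A,B)$ be the part of the sum $\psi(A,B)$ coming from pairs with $|x-y|>r$. Let $H_S$ be the hitting time of a set $S$.

**Lemma 11.** *There is $r_0$ such that, for all integers $r\ge r_0$ and all deterministic $S\subset\mathbb Z^d$,*
$$\mathbb P\big(\psi_r(X[0,H_S),S)>\tfrac13\big)\le\exp(-e^{\gamma r/4}).$$

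*Proof.* We claim the following for large $k$. At the first visit to any ball $B(y,k)$, given the past, the walk hits $y$ before leaving $B(y,2k)$ with probability at least $e^{-\gamma k/8}$.

Fix a small $\delta>0$ and a finite set $\mathcal N\subset B(0,1-3\delta)$ that is $4\delta$-dense in the unit ball. Choose $a\in\mathcal N$ such that $y+ka$ is within $4\delta k$ of the current position. Take a shortest path to a lattice point nearest to $y+ka$, then a path of $\mathcal T(-ka,\delta k)$, then a shortest path to $y$.

All earlier departure sites lie outside $B(y,k)$, so they are at distance at least $\delta k$ from the tube. By (2), (3) and Proposition 10, the probability is at least $\frac12\kappa^{C\delta k}e^{-\delta k}$ for large $k$. This proves the claim when $\delta$ is small.

Let $V_k$ count the $y\in S$ for which $B(y,k)$ is visited before $H_S$. Start a trial at each such first visit, unless a trial is already running, and end it on leaving $B(y,2k)$. Each trial accounts for at most $Ck^d$ points of $S$. By the claim, each is the last with conditional probability at least $e^{-\gamma k/8}$. So for large $k$,
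$$\mathbb P(V_k>e^{\gamma k/2})\le\exp(-e^{\gamma k/4}).$$
Finally,
$$\psi_r(X[0,H_S),S)\le C\sum_{k>r}k^de^{-\gamma k}V_k.$$
A union bound over $k>r$ finishes the proof. ∎

### 5.3 Polynomial lateral growth

**Lemma 12.** *For some $p<\infty$, the event*
$$G^*=G\cap\{|X_{T_n}|\le n^p\text{ for all real }n\ge2\}$$
*has positive probability.*

*Proof.* For $j\ge0$ let $R_j$ be the maximum of $|X_t|$ up to the first time that $|h(X_t)|\ge2^j$. It has finite mean by ellipticity. Put $\Sigma_k=\sum_{j\le k}2^{-j}\mathbb ER_j$. We show that $\Sigma_{k+1}\le C\Sigma_k$. The lemma then follows by Borel–Cantelli.

Nonzero sites of thin paths have height at least $f^{-1}(1)>0$. By Lemma 9, there are therefore $c>0$ and an event $G'\subset G$ of positive probability on which
$$h(X_t)\ge c\big(1+\max_{s\le t}h(X_s)\big)\quad\text{whenever }X_t\neq0.$$
By Markov's inequality, with probability at least $\mathbb P(G')/2$, the event $G'$ occurs and $R_j\le C\Sigma_k2^j$ for all $j\le k$. On this event $X[0,T_{2^k}]$ lies in the cone
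$$\{x:h(x)\ge s|x|\},\qquad s=c/\Sigma_k\le d^{-1/2}.$$

Join four such paths by copies of $e^L$. By Lemma 2 and (8), we get a family $\mathcal F$ of thin bridges in this cone, with $w(\mathcal F)\ge c$ and final heights in $[2^{k+2},C2^k]$.

Let $e'$ be any unit step, and put $u'=\ell+\frac s2e'$ and $u=u'/|u'|$. On the cone, $\frac12h(x)\le x\cdot u'\le\frac32h(x)$. So $\Phi_u\le M_0$ on $\mathcal F$, by (7).

By Lemma 2, at each $u$-record the walk has conditional probability at least $c$ of following $e_u^L\mathcal F$. If it does, it leaves the slab $\{|h|<2^{k+1}\}$ before $X\cdot u'$ has increased by $C2^k$. Apply this at the first passages of $X\cdot u'$ over successive multiples of $(C+2)2^k$. It shows that the maximum of $X\cdot u'$ up to the exit from this slab has mean at most $C2^k$.

Summing over $e'$ gives $\mathbb ER_{k+1}\le C2^k/s\le C2^k\Sigma_k$, as required. ∎

## 6. Coexistence is impossible

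Let $\mathbb Q=\mathbb P(\cdot\mid G^*)$, so that $\mathbb Q\le C\mathbb P$. For $m\le n$, let $I(m,n)$ be the mutual information under $\mathbb Q$ between $X[0,T_m]$ and $X_{T_n}$. It is nondecreasing in $m$. Put $\mathsf M=\sup_th(X_t)$.

### 6.1 Choosing a scale

**Lemma 13.** *For all large $J$ and all $q\in[4,2^{J/2}]$, there is a real $n\in[2^{J-1},2^{2J}]$ such that*
$$I(n/2,n)\le C,\qquad I(n-n/q,n)\le C\log q,\qquad I(n,n)\le CJ,$$
$$\mathbb P(n/2\le\mathsf M\le2n)\le C/J,\qquad\mathbb P(|\mathsf M-n|\le n/q)\le C/q.$$
*The constant $C$ does not depend on $J$ or $q$.*

*Proof.* The bound on $I(n,n)$ holds for every such $n$, by the definition of $G^*$.

Let $N=2^{2J+1}$. Set $\zeta=X_{T_N}$ if $T_N<\infty$ and $|X_{T_N}|\le3N^p$. Otherwise let $\zeta$ be a cemetery symbol. Let $F(b)$ be the conditional entropy under $\mathbb P$ of $\zeta$ given $X[0,T_{N-b}]$. Then $F$ is nondecreasing and $0\le F\le CJ$.

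Choose $b=2^U$, with $U$ uniform on $[J,2J]$. By telescoping, $F(b)-F(b/\rho)$ has mean at most $C\log\rho$ for each $\rho\ge2$. By Fubini's theorem, $\mathbb P(b/4\le\mathsf M\le2b)$ has mean at most $3/J$, and $\mathbb P(|\mathsf M-b|\le2b/q)$ has mean at most $C/q$. By Markov's inequality we can fix $b$ such that
$$F(b)-F(b/4)\le C,\qquad F(b)-F(b/(2q))\le C\log q,$$
$$\mathbb P(b/4\le\mathsf M\le2b)\le C/J,\qquad\mathbb P(|\mathsf M-b|\le2b/q)\le C/q.$$

Let $\Pi$ be the family of values of $X[0,T_{N-b}]$ on $G^*$. Then $w(\Pi)\ge\mathbb P(G^*)$. For $\pi\in\Pi$, let $\mathbb Q_\pi$ be the law of $\pi e^LX'$, where $X'\sim\mathbb Q$. By Lemma 2, $\mathbb P(\cdot\mid\pi)\ge c\,\mathbb Q_\pi$. Under $\mathbb Q_\pi$,
$$\zeta=\pi_*+Le+X'_{T_{n_\pi}},\qquad n_\pi=N-h(\pi_*+Le)\in[b-L-1,b].$$

Write $\mathbb P(\cdot\mid\pi)$ as a mixture of $\mathbb Q_\pi$, with weight $c$, and another law. Conditioning on the component increases mutual information by at most $\log2$. Hence, for $0<a\le b/4$,
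$$F(b)-F(a)=I_{\mathbb P}\big(\zeta;X[0,T_{N-a}]\,\big|\,X[0,T_{N-b}]\big)\ge c\sum_{\pi\in\Pi}w(\pi)I(n_\pi-a,n_\pi)-\log2.$$

Apply this with $a=b/4$ and $a=b/(2q)$. Markov's inequality gives a single $\pi$ such that $n=n_\pi$ satisfies
$$I(n-b/4,n)\le C,\qquad I(n-b/(2q),n)\le C\log q.$$
For large $J$ we have $b/2\le n\le b$ and $b-n\le b/q$. All the claims follow. ∎

### 6.2 The first contact

Fix $n\ge2$. Under a measure $\mathbf P$, let $X\sim\mathbb Q$ and $Y\sim\mathbb P(\cdot\mid D_{-\ell})$ be independent. Put
$$Z=X_{T_n},\qquad S=\{Z+Y_t:t\ge0\}.$$
Thus $S$ is a descending path hanging from $Z$, and $X$ meets $S$ by time $T_n$. We show that the first close approach is unlikely to occur at any height.

For a finite path $\pi$ let $p_\pi(z)=\mathbb Q(Z=z\mid\pi)$, with $p_\pi=0$ if $\mathbb Q(\pi)=0$. These are deterministic functions of $\pi$. Write
$$p_t=p_{X[0,t]},\qquad W_t=\sum_z\max_{s\le t}p_s(z).$$
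Apply Doob's $L\log L$ inequality to each $\mathbb Q$-martingale $p_t(z)/p_0(z)$, and sum with weights $p_0(z)$. Since $x\log^+x\le x\log x+1/2$, this gives
$$\mathbb E_{\mathbb Q}W_{T_m}\le3(1+I(m,n)).\tag{10}$$

**Lemma 14.** *Let $0\le m\le n$ and $r,K\ge1$. The $\mathbf P$-probability that some time $t$ satisfies*
$$T_m\le t\le T_n,\quad\mathrm{dist}(X_t,S)\le r,\quad\psi(X[0,t),S)\le1,\quad W_t\le K\tag{11}$$
*is at most $CK\kappa^{-dr}\sqrt\delta$, where $\delta=\mathbb P(m\le\mathsf M\le n+2dr)$.*

*Proof.* For an infinite path $y$ with any starting point, let $\mathcal F_y$ be the family of paths for which (11), with $S=y$, holds at the final time and at no earlier time. Let $D^z$ be the event that a walk started at $z$ never exceeds height $h(z)$. Since $\mathbb Q\le C\mathbb P$, the probability in question is at most
$$C\sum_z\sum_\pi p_\pi(z)\,w(\pi)\,\mathbb P_z(Y\in D^z,\ \pi\in\mathcal F_Y).$$

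On $\{\pi\in\mathcal F_Y\}$, the departure sites of $\pi$ and the whole path $Y$ have $\psi\le1$. So (1) lets us put both paths in one environment. The sum is at most
$$C\,\mathbb E\Big[\sum_z\sum_tp_t(z)\,P_z^\omega\big(Y\in D^z,\ X[0,t]\in\mathcal F_Y\big)\Big].\tag{12}$$
Here $(\omega,X)\sim\mathbb P$, and the inner probability is over $Y$ only.

Fix $\omega$ and $X$. For each $z$, the events in (12) are disjoint in $t$. Whenever one of them is nonempty,
$$p_t(z)\le\bar p(z):=\sup\{p_s(z):W_s\le K\}.$$
Since $W$ is nondecreasing, $\sum_z\bar p(z)\le K$.

Define
$$g(x)=P_x^\omega(\mathsf M\le n+2dr),\qquad g^*=\sup_{T_m\le t\le T_n}g(X_t),$$
with $g^*=0$ if $T_m=\infty$. Only sites $z$ with $h(z)\le n+1$ contribute to (12). On the union over $t$ of the events there, $Y$ visits a site $y$ within distance $r$ of $X[T_m,T_n]$, and never exceeds height $n+1$.

Such a site can be reached from $X[T_m,T_n]$ in at most $dr$ steps. Hence $P_y^\omega(\mathsf M\le n+1)\le\kappa^{-dr}g^*$. By the strong Markov property for $Y$, (12) is at most $CK\kappa^{-dr}\mathbb Eg^*$.

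Finally, stop $X$ at the first $t\in[T_m,T_n]$ with $g(X_t)>s$. The quenched strong Markov property gives $s\,\mathbb P(g^*>s)\le\delta$. Therefore
$$\mathbb Eg^*\le\int_0^1\min(1,\delta/s)\,ds\le2\sqrt\delta.\qquad∎$$

**Lemma 15.** *For fixed $m$ and $r$, $\mathbf P(\mathrm{dist}(X[0,T_m],S)\le r)\to0$ as $n\to\infty$.*

*Proof.* The law of the finite path $X[0,T_m]$ does not depend on $n$, and $Y$ is independent of $Z$. So it suffices to show, for each fixed site $y$, that $\mathbb P_z(\text{hit }y)\to0$ uniformly over $h(z)\ge n$.

By the quenched Markov property, for $\varepsilon>0$,
$$\mathbb P_z(\text{hit }y)\le P\big(P_y^\omega(A_\ell)<\varepsilon\big)+\varepsilon^{-1}\,\mathbb P\big(-\infty<\inf_th(X_t)\le h(y)-n\big).$$
Let $n\to\infty$ and then $\varepsilon\to0$, using (E1) and (E2). ∎

### 6.3 Proof of Theorem 1(a)

By Proposition 8 it suffices to contradict (6). Put
$$a=1+\frac{4d}\gamma\log\frac1\kappa,\qquad q=J^{2a+1},$$
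and take $n$ from Lemma 13. For a large constant $\Lambda$, independent of $J$, set
$$(m_1,m_2,m_3)=\Big(\frac n2,\ n-\frac nq,\ n\Big),\qquad(K_1,K_2,K_3)=\Lambda\,(1,\ \log q,\ J),$$
$$r_i=\Big\lceil\frac4\gamma\log K_i\Big\rceil.$$
Then $I(m_i,n)\le CK_i/\Lambda$ and $K_i\kappa^{-dr_i}\le CK_i^a$.

For $i=1,2,3$ consider the events
$$\mathcal E_i=\{W_{T_{m_i}}>K_i\},\qquad\mathcal E_i'=\{\psi_{r_i}(X[0,T_{m_i}\wedge H_S),S)>\tfrac13\}.$$
By (10), $\mathbf P(\mathcal E_i)\le1/10$ if $\Lambda$ is large.

The event $\mathcal E_i'$ is determined by $(X[0,T_{m_i}],Z,Y)$. Let $\mathbf P'$ be the product of the three marginal laws. The relative entropy of the joint law with respect to $\mathbf P'$ is $I(m_i,n)$. Under $\mathbf P'$ the set $S$ is independent of the path, so Lemma 11 gives $\mathbf P'(\mathcal E_i')\le Ce^{-K_i}$. The entropy inequality then gives, for large $\Lambda$,
$$\mathbf P(\mathcal E_i')\le\frac{I(m_i,n)+\log2}{K_i-\log C}\le\frac1{10}.$$
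Fix such a $\Lambda$. With probability at least $2/5$, none of these six events occurs.

Consider the time intervals $[0,T_{m_1}]$, $[T_{m_1},T_{m_2}]$ and $[T_{m_2},T_{m_3}]$. Let $i$ be the least index such that the $i$-th interval contains a time $t$ with $\mathrm{dist}(X_t,S)\le r_i$. Let $t$ be the first such time in that interval. These exist because $X_{T_n}\in S$.

At each earlier time in the $j$-th interval, the walk is farther than $r_j$ from $S$. In particular $t\le H_S$. So, outside the six events,
$$\psi(X[0,t),S)\le\tfrac13+\tfrac13+\tfrac13=1,\qquad W_t\le K_i.$$

Fix $m_0$, and take $J$ so large that $m_0\le m_1$. Either $t<T_{m_0}$, or (11) holds with $(m,r,K)=(m_{i-1},r_i,K_i)$. For large $J$ we also have $2dr_i\le n/q$. Lemmas 13, 14 and 15 therefore give, as $J\to\infty$,
$$\frac25\le o(1)+C\,\mathbb P(m_0\le\mathsf M<\infty)^{1/2}+\frac{C(\log q)^a}{\sqrt J}+\frac{CJ^a}{\sqrt q},$$
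where $C$ does not depend on $m_0$.

The last two terms tend to $0$. Letting $J\to\infty$ and then $m_0\to\infty$ gives a contradiction. ∎

## 7. Proof of Theorem 1(b)

Under Guo's condition, (b) follows from (a) and the conditional law of large numbers in [G]. Here is a direct proof under (RM), using empirical measures in the spirit of [V, R2].

If $X_t/t\to0$ a.s., we are done. Otherwise there is a unit lattice vector $\ell$ such that $\limsup X_t\cdot\ell/t>0$ with positive probability. We claim that
$$\mathbb P(\Phi_\ell(X)<\infty,\ X_t/t\text{ converges})>0.\tag{13}$$

Let $\chi_t$ be the indicator that $X\cdot\ell$ has a strict record at time $t$. For each finite path $\pi$, almost surely,
$$\frac1N\sum_{t<N}\chi_t\Big(1\{\theta_tX\text{ begins with }\pi\}-\frac{w(X[0,t]\,\pi)}{w(X[0,t])}\Big)\to0.\tag{14}$$
Indeed, along each residue class of $t$ modulo $|\pi|$, the terms are bounded martingale differences.

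Fix a trajectory that satisfies (14) for all $\pi$ and has $\limsup X_t\cdot\ell/t>0$. By compactness, choose a subsequence of $N$ along which the empirical measures of the shifts of $(X_{t+1}-X_t,\chi_t)_{t\ge0}$ converge to a stationary law $\mu$ with $\mu(\chi_0=1)>0$. Let $\nu$ be the law of the path under $\mu(\cdot\mid\chi_0=1)$. By (14), $\nu(\pi)$ is a limit of averages of ratios $w(\pi_0\pi)/w(\pi_0)$, where $\pi_0$ ends at an $\ell$-record.

By Birkhoff's theorem, $X_t/t$ converges $\nu$-a.s. Also, $\mu$-a.s. on $\{\chi_0=1\}$, the times with $\chi_t=1$ have positive density, and $X\cdot\ell$ increases by at least $1$ between any two of them. So $\lim X_t\cdot\ell/t>0$, $\nu$-a.s.

It follows that, for any $\eta>0$, there is a finite path $\alpha$ with $\nu(\alpha\mathcal B)>0$, where
$$\mathcal B=\{e^{-\gamma\alpha_*\cdot\ell/2}\,\Phi_\ell\le\eta\}.$$
For small $\eta$, (2) and the upper bound in (3) give $\nu(\alpha\mathcal B)\le2\mathbb P(\mathcal B)$. Hence $\mathbb P(\Phi_\ell(X)<\infty)>0$.

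In the other direction, Lemma 2 gives
$$\nu(e_\ell^{L(M)}\mathcal B')\ge\tfrac12\kappa^{L(M)}\,\mathbb P(\mathcal B')$$
for every measurable $\mathcal B'\subset\{\Phi_\ell\le M\}$. So $X_t/t$ converges $\mathbb P$-a.s. on $\{\Phi_\ell<\infty\}$. This proves (13).

By (E1), $\{\Phi_\ell<\infty\}\subset A_\ell$ a.s. Part (a) therefore gives $\mathbb P(A_\ell)=1$. By Lemma 3, every invariant event that meets $\{\Phi_\ell<\infty\}$ with positive probability now has probability one. In particular $X_t/t$ converges a.s., by (13).

Any invariant event or its complement meets $\{\Phi_\ell<\infty\}$ with positive probability. So all invariant events are trivial, and the limit is deterministic. ∎
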